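\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Reentrant Percolation, Negative Correlation, and the Tutte Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The terms in the subgraph expansion of the Tutte polynomial are the weights of the random-cluster model, which has an edge parameter $p$ and a cluster parameter $q$. For $q\ge 1$ the model has a single percolation threshold on every graph. In this paper we show that for small $q>0$ there need be no threshold at all. There are periodic graphs on which the infinite cluster appears and disappears any prescribed number of times as $p$ increases. Moreover, every open subset of a suitable interval is the set of percolating parameters in that interval for some locally finite graph. The proof rests on a dichotomy that holds for each $q<1$, and also for random forests and random connected subgraphs. Either edges are negatively correlated on every graph, or the effective weights of finite two-terminal graphs approximate, locally in $p$, every positive continuous function. A weighted graph on ten vertices places small $q$ in the second case. For forests the dichotomy shows that Kahn's conjecture is equivalent to an inequality, with an arbitrary additive constant, for the mean number of roots of a multiparking function.
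\end{abstract}

\section{Introduction}

Let $G$ be a connected graph on $n$ vertices. For a spanning subgraph $H$ with $c(H)$ components, put $\sigma(H)=c(H)-1$ and $\sigma^*(H)=|E(H)|-n+c(H)$. The Tutte polynomial of $G$ is given by
\begin{equation}\label{tutte}
t_G(1+x,1+y)=\sum_H x^{\sigma(H)}y^{\sigma^*(H)} .
\end{equation}
Kosti\'c and Yan \cite{KY} grouped the terms of \eqref{tutte} by breadth-first search, and obtained a sum over the $G$-multiparking functions in which $x$ marks the roots. When $x$ and $y$ are nonnegative, the same terms are the weights of a random subgraph. We are interested in how this subgraph responds when its edges are made more likely.

Fix $x,y\ge0$, not both zero, and give each edge $e$ a weight $w_e>0$. Write $w^H$ for the product of the weights of the edges of $H$, and choose $H$ with probability proportional to
\begin{equation}\label{measure}
x^{\sigma(H)}y^{\sigma^*(H)}w^H, \qquad\text{where } 0^0=1 .
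\end{equation}
If every weight equals $\beta$, the normalizing sum is $\beta^{n-1}t_G(1+x/\beta,1+y\beta)$. The choice $(x,y)=(q,1)$ and $\beta=p/(1-p)$ gives the \emph{random-cluster model} with parameters $p$ and $q$. The choice $(1,0)$ gives a random spanning forest, and $(0,1)$ gives a random connected spanning subgraph. The last two are uniform when $\beta=1$.

For $q\ge1$ the FKG inequality makes the random-cluster model increasing in $p$, and hence every infinite graph has a critical point \cite{Grimmett}. For $q<1$ that inequality fails. The conjectured substitute is \emph{negative correlation}:
\[
\mathbb P(e,f\in H)\le \mathbb P(e\in H)\,\mathbb P(f\in H)\qquad\text{for distinct edges } e,f .
\]
This was proposed by Kahn \cite{Kahn} for uniform forests, and by Grimmett and Winkler \cite{GW} for uniform connected subgraphs. For the random-cluster model see \cite{GW,Pemantle,Grimmett}. Negative correlation would imply that the probability of a connection between two vertices increases with $p$. It is known for series-parallel graphs and for $K_4$ \cite{Wagner}, and up to a factor $2$ for all graphs \cite{BH}. Recent work treats complete and complete bipartite graphs \cite{TZ1,Gupta,CF}, regular graphs of high degree \cite{TZ2}, wired trees \cite{Park}, and forests with large weights \cite{CR}. Further general bounds are given in \cite{TZ3}.

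The aim of this paper is to show that for small $q$ the critical point itself can fail to exist, and that on a short interval the dependence on $p$ can be arbitrary. By a random-cluster measure on an infinite graph we mean any weak limit of the measures on an exhausting sequence of finite subgraphs, whose boundary vertices may be identified with each other in any way. We say that the graph \emph{percolates} at $(p,q)$ if every such measure almost surely has an infinite cluster. We say that it is \emph{subcritical} at $(p,q)$ if every such measure almost surely has none. A graph is \emph{periodic} if $\ZZ^2$ acts freely on it with finitely many orbits of vertices and edges.

\begin{thm}\label{main}
There is a $q_0>0$ with the following property. If $0<q<q_0$, then every $p_0\in(0,1)$ is interior to a closed interval $I\subset(0,1)$ such that
\begin{enumerate}
\item for any disjoint closed sets $A,B\subseteq I$, some connected periodic simple graph percolates for all $p\in A$ and is subcritical for all $p\in B$;
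\item for any relatively open set $U\subseteq I$, some connected locally finite simple graph percolates for all $p\in U$ and is subcritical for all $p\in I\setminus U$.
\end{enumerate}
\end{thm}

Taking $A$ and $B$ to be interlacing finite sets gives periodic graphs with any number of transitions. In the second part, $I\setminus U$ may be a Cantor set. All edges of these graphs have the same parameter $p$.

Theorem \ref{main} comes from a statement about finite graphs, for which we need a definition.

\begin{defn}
A \emph{network} $N$ is a finite connected loopless graph, possibly with multiple edges, with positive edge weights and two distinct \emph{terminals} $s$ and $t$. Let $Z^+$ be the sum of the terms \eqref{measure} over the spanning subgraphs in which $s$ and $t$ are connected. Let $Z^-$ be the sum of $x^{\sigma(H)-1}y^{\sigma^*(H)}w^H$ over the remaining spanning subgraphs. The \emph{effective weight} of $N$ is $W=Z^+/Z^-$. When all edges have weight $\beta$ we write it as $W_N(\beta)$. We call $N$ \emph{plain} if its graph is simple and its terminals are not adjacent.
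\end{defn}

Spanning trees contribute to $Z^+$, and two-component forests separating $s$ from $t$ contribute to $Z^-$. So $W$ is a positive continuous function of the weights. The terminals are connected with probability $W/(W+x)$.

\begin{thm}\label{dichotomy}
Let $x,y\ge0$, with $xy<1$ and $(x,y)\ne(0,0)$. Exactly one of the following holds.
\begin{itemize}
\item[\bf (M)] Any two edges of any weighted connected graph are negatively correlated, and every function $W_N(\beta)$ is nondecreasing.
\item[\bf (U)] Every $\beta_0>0$ is interior to a closed interval $I\subset(0,\infty)$ on which each positive continuous function is a uniform limit of functions $W_N$ of plain networks.
\end{itemize}
There is a $q_0>0$ such that {\bf (U)} holds for $(x,y)=(q,1)$ whenever $0\le q<q_0$.
\end{thm}

The last sentence implies that the negative correlation conjectures for connected subgraphs and for small $q$ are false (Corollary \ref{false}). The dichotomy says that any such failure, however slight, can be magnified without limit.

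Several of our tools are classical. The series and parallel laws are surveyed by Sokal \cite{Sokal}. Sharpening a threshold by composing networks goes back to Moore and Shannon \cite{MS}. The equivalence of weighted and unweighted negative correlation, included in Proposition \ref{equiv}, was proved for forests by Cocks \cite{Cocks} and by Erickson (see \cite{Erickson}). The closest precedent we know for Theorem \ref{main} is the work of Brightwell, H\"aggstr\"om and Winkler \cite{BHW}, who constructed graphs with nonmonotone phase behavior for the hard-core and Widom--Rowlinson models.

In \S2 we develop the calculus of networks and prove the dichotomy. In \S3 we exhibit a network whose effective weight decreases when one of its edges is strengthened, which completes the proof of Theorem \ref{dichotomy}. Section 4 passes to infinite graphs and proves Theorem \ref{main}. In \S5 we apply the dichotomy to forests and multiparking functions, and we show that for binary matroids negative correlation fails at every $q\in(0,1)$. We do not decide which alternative holds for forests, or for graphs when $q$ is close to $1$. Our $q_0$ comes from a continuity argument and is not estimated.

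\section{Networks and the dichotomy}

Throughout this section $(x,y)$ is fixed as in Theorem \ref{dichotomy}.

\subsection{Substitution}

To \emph{substitute} a network $N$ for an edge $g$ of a graph $G$ is to delete $g$ and attach a copy of $N$ by identifying its terminals with the ends of $g$. If plain networks are substituted for all edges of a network, the result is plain.

\begin{lemma}\label{subst}
Substituting $N$ for an edge $g$ of a network has the same effect on the effective weight as giving $g$ the weight $W(N)$.
\end{lemma}

\begin{proof}
Let $H$ be a spanning subgraph of the new graph, and let $H_N$ be its part in $N$. Let $\bar H$ be the spanning subgraph of the old graph that agrees with $H$ away from $g$, and contains $g$ exactly when $H_N$ connects the terminals of $N$. Two old vertices are connected in $H$ if and only if they are connected in $\bar H$. Counting components and edges gives
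\[
\sigma(H)=\sigma(\bar H)+\sigma(H_N)-\mathbf 1[g\notin\bar H],\qquad
\sigma^*(H)=\sigma^*(\bar H)+\sigma^*(H_N).
\]
Now fix $\bar H$ and sum over $H_N$. This produces the factor $Z^+(N)$ if $g\in\bar H$, and the factor $Z^-(N)$ otherwise. Dividing by $Z^-(N)$ proves the claim.
\end{proof}

For two edges in parallel, and for two edges in series, the definition gives respectively
\begin{equation}\label{sp}
W=w_1+w_2+yw_1w_2,\qquad\qquad
\frac1W=\frac1{w_1}+\frac1{w_2}+\frac{x}{w_1w_2}.
\end{equation}
By Lemma \ref{subst} the same laws hold for networks. Put $\varphi_z(w)=z^{-1}\log(1+zw)$ for $z>0$, and $\varphi_0(w)=w$. Each $\varphi_z$ is an increasing homeomorphism of $[0,\infty)$, with $\varphi_z(w)/w\to1$ as $w\to0$. By \eqref{sp}, the quantity $\varphi_y(W)$ is additive under parallel composition, and $\varphi_x(1/W)$ is additive under series composition.

\begin{lemma}\label{dense}
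For each $\beta>0$, the values $W_N(\beta)$ of plain networks are dense in $(0,\infty)$.
\end{lemma}

\begin{proof}
The effective weight of a long path is arbitrarily small. Parallel copies of this path realize every positive integer multiple of its value of $\varphi_y(W)$.
\end{proof}

\begin{lemma}\label{amp}
Let $0<a<b$ and $\eps>0$. There is a series-parallel network $K$ such that $W_K(w)\le\eps$ for $w\le a$, and $W_K(w)\ge1/\eps$ for $w\ge b$.
\end{lemma}

\begin{proof}
Suppose first that $x>0$. A path of $k$ edges has effective weight
\[
W_k(w)=\frac{x}{(1+x/w)^k-1}.
\]
As $k\to\infty$ we have $W_k(b)\to0$ and $W_k(a)/W_k(b)\to0$. Let $K$ consist of
\[
m_k=\left\lceil \frac{\varphi_y(1/\eps)}{\varphi_y(W_k(b))}\right\rceil
\]
such paths in parallel. Then $W_K(b)\ge1/\eps$, while $\varphi_y(W_K(a))=m_k\varphi_y(W_k(a))\to0$. Since $W_K$ is increasing, any large $k$ will do.

If $x=0$, then $y>0$. The two laws \eqref{sp} are exchanged by inverting all weights and exchanging $x$ with $y$. So we may use the same construction, with series and parallel exchanged, for the numbers $1/b<1/a$.
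\end{proof}

\subsection{Inverting edges}

Both $Z^+$ and $Z^-$ are affine in each weight $w_e$. Hence, once the other weights are fixed, $W$ is a strictly increasing, constant, or strictly decreasing function of $w_e\in(0,\infty)$. In the last case we call $e$ an \emph{inverting edge}. Since this can be tested by comparing $w_e=1$ with $w_e=2$, it is an open condition on the other weights. An edge joining the terminals is never inverting, because it does not occur in $Z^-$.

\begin{prop}\label{equiv}
Fix $\beta>0$. The following are equivalent.
\begin{enumerate}
\item No network has an inverting edge.
\item Any two edges of any weighted connected graph are negatively correlated.
\item Any two edges of any connected simple graph with all weights equal to $\beta$ are negatively correlated.
\end{enumerate}
\end{prop}

\begin{proof}
Loops and bridges are independent of all other edges. So it is enough to consider a graph obtained from a network $N$ by adding an edge $f$ between the terminals. There
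\[
\frac{\mathbb P(f\in H)}{\mathbb P(f\notin H)}
=w_f\,\frac{yZ^++Z^-}{Z^++xZ^-}=w_f\,\frac{yW+1}{W+x},
\]
which is a strictly decreasing function of $W=W(N)$ because $xy<1$. For another edge $e$, the covariance of the events $e\in H$ and $f\in H$ equals $w_e\,\partial\,\mathbb P(f\in H)/\partial w_e$. It is therefore positive if and only if $e$ is inverting in $N$. This proves that (1) and (2) are equivalent, and (2) clearly implies (3).

Suppose that $e$ is inverting in $N$. By Lemmas \ref{subst} and \ref{dense} we can substitute plain networks, with all weights $\beta$, for the other edges of $N$ so that $e$ remains inverting. Give $e$ and $f$ the weight $\beta$. The resulting graph is simple and violates (3).
\end{proof}

\subsection{Switches and uniform approximation}

We first use an inverting edge to build networks that are almost open or almost closed on prescribed sets of parameters.

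\begin{prop}\label{switch}
Suppose that some network has an inverting edge. Then every $\beta_0>0$ is interior to a closed interval $I\subset(0,\infty)$ with the following property. For any disjoint closed sets $A,B\subseteq I$ and any $\eps>0$, there is a plain network $N$ with
\[
W_N\ge1/\eps\ \text{ on } A,\qquad W_N\le\eps\ \text{ on } B .
\]
\end{prop}

\begin{proof}
Let $e$ be inverting in a network $N_0$. Write its effective weight as $F(w,u)$, where $u$ is the weight of $e$ and $w$ lists the other weights, and let $w^*$ be the given value of $w$. Choose $a,b$ with $F(w^*,2)<a<b<F(w^*,1)$. The inequalities $F(w,2)<a$ and $F(w,1)>b$ hold for all $w$ in an open neighborhood $\mathcal O$ of $w^*$. For these $w$ the function $F(w,\cdot)$ is decreasing, so
\begin{equation}\label{gap}
F(w,u)>b\ \text{ for } u\le1,\qquad F(w,u)<a\ \text{ for } u\ge2 .
\end{equation}
By Lemma \ref{dense}, choose a plain network $N_g$ for each edge $g\ne e$ so that the vector $(W_{N_g}(\beta_0))_g$ lies in $\mathcal O$. Let $I$ be a closed interval around $\beta_0$ on which the vector $(W_{N_g}(\beta))_g$ stays in $\mathcal O$. Note that $I$ is now fixed. The rest of the construction has three steps.

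\smallskip\noindent{\bf Step 1: rising switches.}
Let $0<\beta_1<\beta_2$ and $\eta>0$. The effective weight of a path with two edges is strictly increasing in $\beta$. Substitute this path for every edge of a network given by Lemma \ref{amp}. We obtain a plain network with $W\le\eta$ for $\beta\le\beta_1$, and $W\ge1/\eta$ for $\beta\ge\beta_2$.

\smallskip\noindent{\bf Step 2: falling switches.}
In $N_0$, substitute $N_g$ for each $g\ne e$, and substitute a rising switch with $\eta=1/2$ for $e$. By \eqref{gap}, for $\beta\in I$ the result has $W>b$ when $\beta\le\beta_1$, and $W<a$ when $\beta\ge\beta_2$. Substitute it for every edge of a network given by Lemma \ref{amp}. For any $\eta>0$ we obtain a plain network which, for $\beta\in I$, has $W\ge1/\eta$ when $\beta\le\beta_1$, and $W\le\eta$ when $\beta\ge\beta_2$.

\smallskip\noindent{\bf Step 3: combining the switches.}
If $A$ is empty, take a long path. Otherwise choose $\delta>0$ such that $3\delta$ is less than $\min I$ and less than the distance from $A$ to $B$. Cover $A$ by finitely many intervals $[\alpha_j-\delta,\alpha_j+\delta]$ with $\alpha_j\in A$. For each $j$, join in series a switch that rises between $\alpha_j-2\delta$ and $\alpha_j-\delta$, and a switch that falls between $\alpha_j+\delta$ and $\alpha_j+2\delta$. By \eqref{sp} this pair has $W\le\eta$ on $B$, and $W\ge(2\eta+x\eta^2)^{-1}$ on $I\cap[\alpha_j-\delta,\alpha_j+\delta]$. Join all the pairs in parallel. Their number does not depend on $\eta$, so a small $\eta$ gives the required network.
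\end{proof}

\begin{prop}\label{approx}
On the interval $I$ of Proposition \ref{switch}, every positive continuous function is a uniform limit of functions $W_N$ of plain networks.
\end{prop}

\begin{proof}
Write $S_N=\varphi_y\circ W_N$. These functions add under parallel composition. We claim that if $R$ is a positive continuous function on $I$ with maximum $M$, then there is a plain network $N$ with
\begin{equation}\label{step}
0<R-S_N\le\tfrac{31}{32}M\qquad\text{on } I .
\end{equation}
Given a target function $T$, start with $R=\varphi_y\circ T$ and apply the claim repeatedly to the remainder. The parallel compositions of the networks so obtained have $S_N\to\varphi_y\circ T$ uniformly, and hence $W_N\to T$ uniformly.

We now prove the claim. By Lemma \ref{dense}, each point of $I$ has a neighborhood on which $M/16<S_L<M/8$ for some plain network $L$. By compactness we can divide $I$ into closed intervals $J_1,\dots,J_r$ of a common length $\ell$, and choose plain networks $L_j$, so that $M/16<S_{L_j}<M/8$ on
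\[
J_j^+=\{\beta\in I:\ \operatorname{dist}(\beta,J_j)<\ell/2\}.
\]
Each point of $I$ lies in at most two of the sets $J_j^+$. The closed sets
\[
A_j=J_j\cap\{R\ge 2M/3\},\qquad B_j=(I\setminus J_j^+)\cup\{R\le M/2\}
\]
are disjoint. Let $N_j$ be the series composition of $L_j$ with a network given by Proposition \ref{switch} for $A_j$ and $B_j$. Fix $\eta>0$ with $r\eta<\min(M/4,\min R)$. If $\eps$ is small enough, then \eqref{sp} gives
\[
S_{N_j}<M/8\ \text{ on } J_j^+,\qquad
S_{N_j}\ge M/32\ \text{ on } A_j,\qquad
S_{N_j}\le\eta\ \text{ on } B_j .
\]
Let $N$ be the parallel composition of $N_1,\dots,N_r$. Where $R\le M/2$ we have $S_N\le r\eta<R$. Elsewhere $S_N\le M/4+r\eta<M/2<R$. Finally, $S_N\ge M/32$ wherever $R\ge2M/3$. Together these give \eqref{step}.
\end{proof}

If no network has an inverting edge, then $W$ is nondecreasing in each weight, and Proposition \ref{equiv} gives {\bf (M)}. Otherwise Proposition \ref{approx} gives {\bf (U)}. The two cannot hold together, since a strictly decreasing function is not a limit of nondecreasing ones. This proves Theorem \ref{dichotomy} apart from its last sentence.

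\section{An example of an inverting edge}

In this section $(x,y)=(0,1)$, except in the final continuity argument. The idea is to use an edge that has no effect on the electrical behavior of a graph at four marked vertices, but does change the weight of the forests that pair those vertices.

Let $K$ be the graph with four \emph{ports} $1,2,3,4$ and four inner vertices $a,b,c,d$, whose twelve edges have the following weights.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
edges & $a3,\ a4$ & $b1,\ b2$ & $c3,\ c4$ & $d1,\ d2$ & $ab$ & $bc$ & $cd$ & $e=da$\\ \hline
weight & $1$ & $11$ & $11$ & $1$ & $3$ & $4$ & $3$ & $v$\\ \hline
\end{tabular}
\end{center}
Add two terminals $s$ and $t$, and join each of them to each port by an edge of weight $1$. Multiply all twenty weights by $\eps>0$, and call the resulting network $N_\eps$.

For a partition $\pi$ of the ports, let $f_\pi=f_\pi(v)$ be the total weight of the spanning forests of $K$ in which every tree contains a port and the ports are partitioned according to $\pi$. Write $f_0$ for $f_{1|2|3|4}$. If the blocks of $\pi$ have sizes $n_1,\dots,n_j$, put $m(\pi)=\prod_i 2n_i$ and $Q(\pi)=\sum_i n_i^2$. Define
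\[
\Phi(v)=\frac{\sum_\pi f_\pi\, m(\pi)\,Q(\pi)}{\sum_\pi f_\pi\, m(\pi)} .
\]

\begin{lemma}\label{expand}
For fixed $v>0$, as $\eps\to0$,
\[
1+W(N_\eps)=(1+\eps)^2\left(1+\frac{\eps^2}{8}\,\Phi(v)+O(\eps^3)\right).
\]
\end{lemma}

\begin{proof}
Since $x=0$, the subgraphs contributing to $Z^++Z^-$ are those in which every vertex is connected to a terminal. Let $H$ be the part of such a subgraph that lies in $K$. Every component of $H$ contains a port. Suppose that the components contain $n_1,\dots,n_j$ ports, and put $u_i=(1+\eps)^{n_i}-1$. The ways of attaching the $i$th component to $s$ alone have total weight $u_i$, and the same is true for $t$. The ways of attaching it to both have total weight $u_i^2$. The terminals are separated exactly when no component is attached to both. Hence
\[
Z^-=\sum_H w^H\prod_i 2u_i,\qquad Z^++Z^-=\sum_H w^H\prod_i(2u_i+u_i^2).
\]
Let $\mathbb E$ denote the average over $H$ with the weights occurring in $Z^-$, and put $\theta=\log(1+\eps)$. Since $\sum_i n_i=4$,
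\[
1+W=\mathbb E\prod_i\left(1+\frac{u_i}2\right)
=(1+\eps)^2\,\mathbb E\prod_i\cosh\frac{n_i\theta}2
=(1+\eps)^2\left(1+\frac{\eps^2}8\,\mathbb E\sum_i n_i^2+O(\eps^3)\right).
\]
The weight of $H$ has order $\eps^{|E(H)|+j}$. We have $|E(H)|+j\ge8$, with equality exactly when $H$ is a forest. Also $2u_i=2n_i\eps+O(\eps^2)$. Therefore $\mathbb E\sum_i n_i^2=\Phi(v)+O(\eps)$.
\end{proof}

We use two forms of the matrix-tree theorem, both contained in \cite{Chaiken}. Let $L$ be the weighted Laplacian of $K$, and let $P$ be the diagonal matrix with entries $1$ at the ports and $0$ elsewhere. First,
\begin{equation}\label{mt}
\det(L+rP)=\sum_\pi f_\pi\prod_i rn_i ,
\end{equation}
and $f_0$ is the determinant of the submatrix of $L$ indexed by the inner vertices. Second, regard the weights as conductances and send a unit current from $1$ to $4$. The resulting potential $h$ satisfies Kirchhoff's formula
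\begin{equation}\label{kirch}
h(2)-h(3)=\frac{f_{12|34}-f_{13|24}}{f_{1234}} .
\end{equation}

\begin{lemma}\label{decr}
The function $\Phi$ is strictly decreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
We first show that the harmonic extension to $K$ of a function on the ports does not depend on $v$. It is enough to check a basis. Constants extend to constants. The functions $(1,-1,0,0)$ and $(0,0,1,-1)$ extend by zero. The function $(1,1,-1,-1)$ extends by
\[
h(a)=h(d)=0,\qquad h(b)=\tfrac23,\qquad h(c)=-\tfrac23 .
\]
Indeed, the equations at $a$ and $b$ are $-2+3\cdot\frac23=0$ and $22\cdot\frac13-3\cdot\frac23-4\cdot\frac43=0$, and those at $d$ and $c$ are their negatives. In every case $h(a)=h(d)$, so no current passes through $e$.

It follows that the Schur complement $\Lambda$ of $L$ onto the ports, which maps potentials at the ports to currents at the ports, does not depend on $v$. Now $\det(L+rP)=f_0\det(\Lambda+rI)$. By \eqref{mt}, for each $j$ the number
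\[
D_j=\frac1{f_0}\sum_{\pi\text{ with $j$ blocks}}f_\pi\,m(\pi)
\]
does not depend on $v$. The value of $Q(\pi)$ is $16$, $10$, $6$ or $4$ when $\pi$ has $1$, $2$, $3$ or $4$ blocks, with the exception of the three partitions into two pairs. These have $Q(\pi)=8$ and $m(\pi)=16$. Thus
\begin{equation}\label{phi}
\Phi(v)=\frac{16D_1+10D_2+6D_3+4D_4-32\,(f_{12|34}+f_{13|24}+f_{14|23})/f_0}{D_1+D_2+D_3+D_4}.
\end{equation}
The left side of \eqref{kirch} is determined by $\Lambda$, and $f_{1234}/f_0=D_1/8$. So $(f_{12|34}-f_{13|24})/f_0$ is constant. Also $f_{14|23}=f_{13|24}$ by symmetry. By \eqref{phi}, it remains to show that $f_{13|24}/f_0$ is strictly increasing.

A forest of type $13|24$ contains disjoint paths from $1$ to $3$ and from $2$ to $4$. Each path uses one of $b,d$ and one of $a,c$, so the two paths make up the whole forest. Their middle edges are either $ba$ and $dc$, or $bc$ and $da$. In each case there are two ways to assign the middle edges to the paths. Hence
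\[
f_{13|24}=2\,(11\cdot3)^2+2\,(11\cdot4\cdot11)\,v=242\,(9+4v).
\]
The inner submatrix of $L$ commutes with the exchange $a\leftrightarrow d$, $b\leftrightarrow c$. Splitting it into its even and odd parts gives
\[
f_0=\det\begin{pmatrix}5&-3\\-3&25\end{pmatrix}\det\begin{pmatrix}5+2v&-3\\-3&33\end{pmatrix}
=696\,(26+11v).
\]
The ratio $(9+4v)/(26+11v)$ is strictly increasing, since $4\cdot26-9\cdot11=5>0$.
\end{proof}

By Lemmas \ref{expand} and \ref{decr} we can fix $\eps>0$ so that $W(N_\eps)$ is larger at $v=1$ than at $v=2$. For these fixed weights and $y=1$, the effective weight is a continuous function of $x\ge0$. So there is a $q_0\in(0,1)$ such that $e$ is inverting for $(x,y)=(q,1)$ whenever $0\le q<q_0$. By Proposition \ref{approx}, this completes the proof of Theorem \ref{dichotomy}. Proposition \ref{equiv} also gives the following.

\begin{cor}\label{false}
There is a simple graph in which two edges of the uniform connected spanning subgraph are strictly positively correlated. Such a graph also exists for the random-cluster model, for each $q\in(0,q_0)$ and each $p\in(0,1)$.
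\end{cor}

\section{Percolation on decorated lattices}

Let $0<q<1$, $(x,y)=(q,1)$ and $\beta=p/(1-p)$. For a plain network $N$, let $\ZZ^2[N]$ be obtained by substituting a copy of $N$ for every edge of the square lattice, with $s$ at the left or lower end. This graph is connected, simple and periodic. We use Kesten's theorem \cite{Kesten} that independent bond percolation on $\ZZ^2$ almost surely has an infinite cluster when its parameter exceeds $1/2$, and almost surely has none when the parameter is less than $1/2$.

\begin{prop}\label{perc}
The graph $\ZZ^2[N]$ percolates at $(p,q)$ if $W_N(\beta)>1$, and it is subcritical at $(p,q)$ if $W_N(\beta)<q$.
\end{prop}

\begin{proof}
Put $W=W_N(\beta)$. Call a copy of $N$ \emph{open} if the random subgraph connects its terminals inside the copy. Since the copies are finite, there is an infinite cluster if and only if the open copies form an infinite cluster in $\ZZ^2$.

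Consider a finite subgraph containing a given copy in its interior, with any identification of boundary vertices. Condition on all edges outside the copy. If they connect the terminals, the copy is open and closed with weights proportional to $Z^+$ and $Z^-$. If they do not, the weights are proportional to $Z^+$ and $qZ^-$. So the conditional probability that the copy is open lies between
\[
\frac{W}{W+1}\qquad\text{and}\qquad\frac{W}{W+q}.
\]
By averaging, the same bounds hold if we condition only on the states of finitely many other copies. In this form they are inequalities between probabilities of local events, and so they pass to weak limits.

Reveal the copies one at a time. The bounds give a coupling in which the set of open copies contains an independent percolation with parameter $W/(W+1)$, and is contained in one with parameter $W/(W+q)$. The first parameter exceeds $1/2$ if $W>1$. The second is less than $1/2$ if $W<q$.
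\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q_0$ be as in \S3, and let $0<q<q_0$. Take the interval of Proposition \ref{switch} around $\beta_0=p_0/(1-p_0)$, and let $I$ be the corresponding interval of values of $p$.

For the first part, Proposition \ref{switch} gives a plain network $N$ with $W_N>1$ on $A$ and $W_N<q$ on $B$. By Proposition \ref{perc}, the graph $\ZZ^2[N]$ is as required.

For the second part, write $U$ as a union of closed sets $A_1,A_2,\dots$. Choose plain networks $N_j$ with $W_{N_j}>1$ on $A_j$ and $W_{N_j}<q$ on $I\setminus U$. Take disjoint graphs $\Gamma_j=\ZZ^2[N_j]$, and join the origin of $\Gamma_j$ to the origin of $\Gamma_{j+1}$ by a new edge for each $j$. The result is connected, simple and locally finite. The proof of Proposition \ref{perc} applies inside each $\Gamma_j$, because its bounds hold whatever happens outside the copy.

If $p\in U$, then some $\Gamma_j$ almost surely contains an infinite cluster. If $p\in I\setminus U$, then almost surely none of them does. In that case an infinite cluster would have to contain all but finitely many of the new edges. But each edge is present with conditional probability at most $\beta/(\beta+q)<1$, so this event has probability zero.
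\end{proof}

\textsc{Remark}. The restriction to an interval $I$ cannot be removed. The conditional probability that an edge is present lies between $p$ and $p^+=p/(p+q(1-p))$. Hence a graph that percolates at $p$ also percolates at every $p'\ge p^+$. So $I$ cannot contain both $p$ and $p^+$.

\section{Forests, multiparking functions, and matroids}

For a connected graph $G$, let $\rho(G)$ be the mean number of components of a uniform spanning forest. By the bijections of Kosti\'c and Yan \cite{KY}, this is also the mean number of roots of a uniform $G$-multiparking function. Write $G/st$ for the graph obtained by identifying two distinct vertices $s$ and $t$. The next result shows that Kahn's conjecture would follow from an estimate with any constant error.

\begin{thm}\label{forests}
The following are equivalent.
\begin{enumerate}
\item Any two edges of the uniform spanning forest of any simple graph are negatively correlated.
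\item $\rho(G)\le\rho(G/st)+1$ for every connected simple graph $G$ and all $s\ne t$.
\item There is a constant $C$ such that $\rho(G)\le\rho(G/st)+C$ for every connected simple graph $G$ and all $s\ne t$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $(x,y)=(1,0)$, and regard $G$ as a network $N$ on $n$ vertices with all weights $\beta$. Then $Z^++Z^-$ enumerates the spanning forests of $G$ by their number of edges, and $Z^-$ does the same for $G/st$. Taking the logarithmic derivative of their ratio at $\beta=1$ gives
\begin{equation}\label{rho}
\frac{W_N'(1)}{1+W_N(1)}=\bigl(n-\rho(G)\bigr)-\bigl(n-1-\rho(G/st)\bigr)=1+\rho(G/st)-\rho(G).
\end{equation}
If (1) holds, then by Proposition \ref{equiv} there are no inverting edges. So $W_N'(1)\ge0$, which is (2). Clearly (2) implies (3).

Suppose that (1) fails. As in the proof of Proposition \ref{equiv}, there is a network with all weights $1$ that has an inverting edge $e$ and is obtained by substituting plain networks for all edges other than $e$. Let $F(\beta,u)$ be its effective weight when $e$ has weight $u$ and the other edges have weight $\beta$. Since $F(1,u)$ is a decreasing fractional linear function, $\partial F/\partial u<0$ at $(1,1)$.

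For $k\ge2$, let $U_k$ consist of $2^k-1$ paths of length $k$ in parallel. Then
\[
W_{U_k}(\beta)=\frac{2^k-1}{(1+1/\beta)^k-1},\qquad W_{U_k}(1)=1,\qquad W_{U_k}'(1)\ge\frac k2 .
\]
Substituting $U_k$ for $e$ gives a plain network $N_k$ with $W_{N_k}(\beta)=F(\beta,W_{U_k}(\beta))$. The value $W_{N_k}(1)$ does not depend on $k$, while $W_{N_k}'(1)\to-\infty$ by the chain rule. By \eqref{rho}, statement (3) fails.
\end{proof}

Finally we turn to $q$ close to $1$. The random-cluster model with $p=1/2$ on a matroid with rank function $r$ gives each subset $X$ of the ground set a weight $q^{-r(X)}$. Seymour and Welsh \cite{SW} found a binary matroid with positively correlated elements in a random basis, and Huh, Schr\"oter and Wang \cite{HSW} used spikes to obtain larger correlations. Large spikes work for every $q\in(0,1)$.

\begin{prop}
For every $q\in(0,1)$ there is a binary matroid in which two elements are strictly positively correlated in the random-cluster model with $p=1/2$.
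\end{prop}

\begin{proof}
Let $f,z_1,\dots,z_k$ be a basis of $\mathbb F_2^{k+1}$, with $k\ge2$. The matroid consists of $f$, the vector $e=z_1+\dots+z_k$, and the $k$ \emph{legs} $\{z_i,z_i+f\}$. Let $X$ range over the subsets of the union of the legs, with probability proportional to $q^{-r(X\cup f)}$. The legs are then independent, and $X$ contains $0$, $1$ or $2$ elements of a given leg with probabilities proportional to $q$, $2$ and $1$.

Let $\alpha$ be the probability that $X$ meets every leg, $\gamma$ the probability that it contains no whole leg, and $\delta$ the probability of both. Thus
\[
\alpha=\Bigl(\frac{3}{3+q}\Bigr)^k,\qquad
\gamma=\Bigl(\frac{2+q}{3+q}\Bigr)^k,\qquad
\delta=\Bigl(\frac{2}{3+q}\Bigr)^k .
\]
For $Y\subseteq\{e,f\}$ let $Z_Y=\sum_X q^{-r(X\cup Y)}$, scaled so that $Z_f=1$. The set $X$ spans $f$ exactly when it contains a whole leg. The set $X\cup f$ spans $e$ exactly when $X$ meets every leg. If $X$ contains no whole leg, then $X\cup e$ spans $f$ exactly when $X$ meets every leg and contains an odd number of the vectors $z_i+f$. Hence
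\[
Z_\emptyset=1-(1-q)\gamma,\qquad
Z_{ef}=\alpha+\frac{1-\alpha}q,\qquad
Z_e=Z_{ef}-(1-q)\Bigl(\frac{\gamma-\delta}q+\frac\delta2\Bigr).
\]
The covariance of $e$ and $f$ has the sign of
\[
Z_\emptyset Z_{ef}-Z_eZ_f=\frac{1-q}{q}\Bigl((1-q)\,\alpha\gamma-\bigl(1-\tfrac q2\bigr)\delta\Bigr).
\]
This is positive for large $k$, because $\alpha\gamma/\delta=\bigl((6+3q)/(6+2q)\bigr)^k\to\infty$.
\end{proof}

So if {\bf (M)} holds for some $q\in(0,1)$, its proof must use properties of graphs that binary matroids do not share. If it fails for some such $q$, then Propositions \ref{switch} and \ref{perc} show that both conclusions of Theorem \ref{main} hold for that $q$.

\end{document}
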